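\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conjFKL}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\er}{{\rm e}}
\newcommand{\EEE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathcal B}
\newcommand{\EX}{\mathcal E}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A law of large numbers for Pratt trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H(p)$ be the height of the Pratt tree of a prime $p$. Ford, Konyagin and
Luca conjectured that $H(p)$ has normal order $\er\log\log p$. We prove the
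lower bound in this conjecture, and we prove the full asymptotic for the tree
from which the primes below $\exp\{(\log\log p)^{16}\}$ have been deleted. We
also find the upper large deviation rate of that height, and the size of the
largest prime factor of the $k$-th iterate of Euler's function when
$k\asymp\log\log n$. Finally, we give an exact criterion for the deleted primes
to be harmless. It shows that the conjecture implies $H(q)\le(1+o(1))\log q$ for
\emph{every} prime $q$. Apart from classical tools, the proofs use one bilinear
estimate from a recent preprint of OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
For primes $q$ and $p$, write $q\prec p$ if $q\mid p-1$. A \emph{prime chain} is
a sequence $p_1\prec\cdots\prec p_k$. The chains ending at $p$ are the paths from
the root of the \emph{Pratt tree} of $p$, and the height $H(p)$ is the largest
number of terms in such a chain. Put $\log_2x=\log\log x$. K\'atai \cite{Ka}
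showed that $H(p)\gg\log_2p$ for almost all $p$, that is, for all but
$o(\pi(x))$ primes up to $x$. Ford, Konyagin and Luca \cite{FKL} proved that
\begin{equation}\label{FKLbounds}
0.942\log_2p\le H(p)\le(\log p)^{0.9503}
\end{equation}
for almost all $p$. They modelled the tree by a branching random walk with
Poisson--Dirichlet displacements, which led them to the following prediction
\cite[Conjecture 2]{FKL}.

\begin{conjFKL}
$H(p)$ has normal order $\er\log_2p$.
\end{conjFKL}

They deduced the lower bound from the Elliott--Halberstam conjecture (EH), and
saw no way to obtain the upper bound even from EH together with a uniform prime
$k$-tuples conjecture. A recent preprint of OpenAI \cite{OAI} establishes the
Poisson--Dirichlet law for the prime factors of $p-1$, which describes the first
level of the tree. Here we follow the tree through $\asymp\log_2p$ levels.

Let $H(p;z)$ be the largest number of terms in a chain which ends at $p$ and
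consists of primes exceeding $z$, and put
\[
y(p)=\exp\{(\log_2p)^{16}\}.
\]

\begin{thm}\label{LLN}
For every $\eps>0$, almost all primes $p$ satisfy
\[
\Big|H(p;z)-\er\log\frac{\log p}{\log z}\Big|\le\eps\log_2p
\qquad\text{for all }z\in[y(p),p].
\]
In particular, $H(p;y(p))$ has normal order $\er\log_2p$.
\end{thm}

Since $H(q)\le\frac{\log q}{\log2}+1$ for every prime $q$, both bounds in
\eqref{FKLbounds} are improved.

\begin{cor}\label{corH}
For almost all $p$, we have $(\er-o(1))\log_2p\le H(p)\ll(\log_2p)^{16}$.
\end{cor}

In the model, the expected number of nodes at level $a\log_2p$ is
$(\log p)^{g(a)+o(1)}$, where
\[
g(a)=a-a\log a.
\]
The same function gives the frequency of unusually tall trees.

\begin{thm}\label{LD}
For each fixed $a>\er$,
\[
|\{p\le x:H(p;y(p))\ge a\log_2p\}|=\pi(x)(\log x)^{g(a)+o(1)}.
\]
In particular, $H(p)/\log_2p$ is unbounded.
\end{thm}

\subsection{}
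Let $\phi_k$ and $\lambda_k$ be the $k$-th iterates of the functions of Euler and
Carmichael, and let $P^+(n)$ be the largest prime factor of $n$. Erd\H os,
Granville, Pomerance and Spiro \cite{EGPS} conjectured that
$P^+(\phi_k(n))\le n^\eps$ for most $n$ once $k$ is large, and this is
\cite[Theorem 5]{FKL}. Lamzouri \cite{Lam} found the distribution of
$P^+(\phi_k(n))$ for fixed $k$, assuming EH. For the connection between $H(p)$
and the iterates of $\lambda$, see Harland \cite{Har}. We obtain the exact rate
at which the iterates become smooth.

\begin{thm}\label{iterates}
Fix $0<a<\er$ and let $k=\lfloor a\log_2n\rfloor$. For almost all integers $n$,
each of $P^+(\phi_k(n))$ and $P^+(\lambda_k(n))$ is
$\exp\{(\log n)^{1-a/\er+o(1)}\}$.
\end{thm}

\subsection{}
We do not prove the upper bound in the Conjecture for the whole tree. The primes
below $y(p)$ present a problem of a different kind. A prime $q$ which is at most
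a small power of $\log p$ occurs in almost every tree, and it occurs near the
bottom. Thus a single $q$ with a very tall tree raises the height for almost all
$p$ of a suitable size. The next theorem measures this effect exactly. Let
\[
U(k)=\sum_{\substack{q\le\exp(k^{17})\\H(q)\ge k}}\frac1q,\qquad
\gamma=\liminf_{k\to\infty}\frac{-\log U(k)}{k}\in[0,\infty].
\]

\begin{thm}\label{criterion}
Let $c^*\le\infty$ be the infimum of the numbers $c$ such that
$H(p)\le c\log_2p$ for almost all $p$. Then $c^*=\er$ if $\gamma\ge1$, and
$c^*=\er^\gamma/\gamma$ if $0\le\gamma<1$. Hence the Conjecture is true if and
only if $\gamma\ge1$.
\end{thm}

\begin{cor}\label{Cunn}
The Conjecture implies that $H(q)\le(1+o(1))\log q$ as $q\to\infty$ through all
primes. In particular, it implies that every Cunningham chain
$p,2p+1,4p+3,\dots$ of $k$ primes satisfies
$k\le(\frac1{1-\log2}+o(1))\log p$.
\end{cor}

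\begin{remark}
If $2$ is a primitive root modulo a prime $\ell<\min(k,p)$, then the first term
of such a Cunningham chain satisfies $\ell\mid p+1$. The last assertion of
Corollary \ref{Cunn} therefore holds if these $\ell$ have lower density at least
$1-\log2=0.306\ldots$ among the primes. Under the Generalized Riemann Hypothesis
their density is $0.373\ldots$ \cite{Ho67}, while the unconditional result of
\cite{OAI2} gives $\gg x/\log^2x$ of them up to $x$. We know no other approach.
See \cite{Kan} and \cite{Mor} for more on Cunningham chains.
\end{remark}

\subsection{}
Our one non-classical input is \cite[Theorem 3.1]{OAI}, stated below as
Theorem A. It comes from an unrefereed preprint, and we quote it without proof.
It is used only for Proposition \ref{AP}, which also follows from EH. The upper
bound in Corollary \ref{corH} does not depend on it (see Remark \ref{indep}).

Proposition \ref{AP} shows that for a typical prime $q$, the numbers
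$\log_2p-\log_2q$, for $p\succ q$ weighted by $q/p$, are distributed like
Lebesgue measure on compact subsets of $(0,\infty)$. The exceptional $q$ are
rarer than any power of the logarithm, which is what allows $\asymp\log_2x$
iterations. The main obstacle to an upper bound, as in \cite{FKL}, comes from
steps with $p=q^{1+o(1)}$, about which even EH says nothing. In Section
\ref{sec:upper} we attach each run of very small steps to the larger step before
it, and we control the resulting blocks by a high moment estimate. Section
\ref{sec:lower} grows chains upward from an arbitrary sparse set of primes. The
theorems are deduced in Sections \ref{sec:proofs} and \ref{sec:small}.

\medskip
{\bf Notation.} The letters $p,q,\ell$ denote primes, and $x$ is large in terms
of all fixed parameters. Implied constants may depend on those parameters. We put
\[
L=\log x,\qquad K=\log_2x,\qquad \mu(S)=\sum_{p\in S}\frac1p,\qquad
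s(q,p)=\log_2p-\log_2q .
\]
A step $q\prec p$ is a \emph{link}, with \emph{multiplier} $(p-1)/q$. We write
$q\prec_kp$, and say that $p$ is $k$ links above $q$, if a chain with $k$ links
leads from $q$ to $p$. The least prime factor of $n$ is $P^-(n)$, and $\tau(n)$
is the number of divisors. The fundamental lemma of the sieve, the large sieve,
and the theorems of Brun--Titchmarsh and Bombieri--Vinogradov are used in their
standard forms \cite{HR,IK}. In particular,
\begin{equation}\label{BTsum}
\sum_{\substack{p\le x\\p\equiv1\ ({\rm mod}\ d)}}\frac1p\ll\frac K{\phi(d)}
\qquad(d\ge1).
\end{equation}

\section{Primes in progressions to large prime moduli}\label{sec:AP}

\begin{prop}\label{AP}
Fix $0<\eta<\frac12$, $1<c\le2$ and $\eps,A>0$. For large $x$, the primes
$q\in[x^\eta,x^{1-\eta}]$ with
\[
\Big|\pi(cx;q,1)-\pi(x;q,1)-\frac{(c-1)x}{qL}\Big|>\frac{\eps x}{qL}
\]
form a set of $\mu$-measure at most $L^{-A}$.
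\end{prop}

Let $W=\exp(L^{0.24})$ and $V=\prod_{\ell\le W}(1-1/\ell)$. Call $n$
\emph{rough} if it has no prime factor $\le W$, and put
\[
r(n)=V^{-1}\one_{n\text{ rough}},\qquad
\varpi(n)=\one_{n\text{ prime},\ n>W}\log n .
\]
Given fixed exponents $0.1<\alpha_1<\dots<\alpha_J<0.2$, let the \emph{band}
$\mathcal P_i$ be the set of primes in $[\exp(L^{\alpha_i}),\exp(2L^{\alpha_i})]$.
Thus $\mu(\mathcal P_i)\to\log2$. Let $\omega_i(h)$ count the primes of
$\mathcal P_i$ dividing $h$, and put
\begin{equation}\label{weight}
\WW(h)=\prod_{i=1}^J\frac{2^{1-\omega_i(h)}\omega_i(h)}{\mu(\mathcal P_i)} .
\end{equation}
The following is \cite[Theorem 3.1]{OAI}, with the parameters called $q$ and $v$
there equal to $\frac12$ and $0$.

\begin{theoremA}
Fix $\delta,C,D>0$, then fix $J$ sufficiently large in terms of $\delta,C,D$, and
fix any exponents $\alpha_i$ as above. Let $M,N\ge x^\delta$ with $MN\asymp x$,
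and let $I\subseteq[M,2M]$ be an interval. Let $\beta$ be supported on the rough
integers in $[N,2N]$, with $|\beta|\le L^C$. Let $|F|\le1$, with
$F(\ell h)=F(h)$ for every prime $\ell$ in the bands. Then
\[
\sum_{m\in I}\sum_n\Big(\one_{m\text{ \rm prime}}-\frac{r(m)}{\log m}\Big)
\beta(n)F(mn-1)\WW(mn-1)\ll xL^{-D}.
\]
\end{theoremA}

As in \cite{OAI}, we use this to replace the prime factors of a composite number
by rough numbers. There the resulting sums are treated by a second correlation
theorem. We evaluate them instead by the method of moments, in the spirit of
Bombieri's asymptotic sieve \cite{Bom}.

\begin{lem}\label{asieve}
Fix $\eta,c,A$ as above and let $x\to\infty$ along a sequence. Let
$Y\gg xL^{-A}$, and let $0\le a_n\le L$ be supported on $(x,cx]$. Suppose that
\begin{equation}\label{I}
\sum_{d\mid n}a_nr(n)=\frac Yd\big(1+O(L^{-5})\big)
\qquad(d\le x^{\eta/2},\ d\text{ rough}).
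\end{equation}
Suppose also that for each fixed $\delta>0$ and $j\ge1$,
\begin{equation}\label{II}
\sum_{m\in I}(\varpi(m)-r(m))\sum_n\beta(n)a_{mn}=o(Y),
\end{equation}
uniformly for intervals $I\subseteq[x^\delta,x^{1-\delta}]$ and for $\beta$
supported on rough integers with $|\beta(n)|\le(L\tau(n))^j$. Then
$\sum_pa_p\sim Y/L$.
\end{lem}

\begin{proof}
By Cauchy's inequality, the sum of $(L\tau(n))^{O(1)}$ over the rough $n\le2x$
which are not squarefree is $\ll xL^{O(1)}W^{-1/2}$. Such $n$ are therefore
negligible in all sums below. For $\mathbf f=(f_1,\dots,f_j)\in\{r,\varpi\}^j$,
define a positive measure $\nu_{\mathbf f}$ on $[0,2]^j$ by
\[
\int G\,d\nu_{\mathbf f}=\frac1{YL^{j-1}}\sum_{n_1,\dots,n_j}a_{n_1\cdots n_j}
f_1(n_1)\cdots f_j(n_j)\,G(u_1,\dots,u_j),\qquad u_i=\frac{\log n_i}L .
\]
We first show that
\begin{equation}\label{tight}
\nu_{\mathbf f}([0,2]^j)\ll_j1,\qquad
\nu_{\mathbf f}(\{u_i\le\delta\})\ll_j\delta+o(1).
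\end{equation}
Put $\kappa=\eta/(4j)$, and split the sum according to which variables exceed
$x^\kappa$. Suppose that $t$ of them do, so $t\ge1$. The product $d$ of the others
is rough and at most $x^{\eta/4}$. If $t\ge2$, each large variable is at most
$2x^{1-\kappa}$, and by \eqref{II} we may replace its weight by $\varpi$ at a cost
$o(Y)$. By \eqref{I} and an upper bound sieve with the primes in $(W,x^\kappa]$,
\[
\sum_{P^-(N)>x^\kappa}a_{dN}\ll_j\frac Y{dL}.
\]
So the sum over the large variables is $\ll_jYL^{t-1}/d$. If $t=1$ and the large
variable has weight $r$, this bound is immediate from \eqref{I}. Summing over the
small variables by means of $\sum_{n\le x^\delta}f_i(n)/n\ll\delta L+1/V$ gives
\eqref{tight}.

Pass to a subsequence on which every $\nu_{\mathbf f}$ converges weakly. The
limits are supported on the simplex $u_1+\dots+u_j=1$. Let $j\ge2$. By
\eqref{II}, changing $f_i$ alters by $o(1)$ the measure of any box on which
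$\delta\le u_i\le1-\delta$. By \eqref{tight}, the remaining values of $u_i$ carry
mass $O_j(\delta)+o(1)$, since $u_i>1-\delta$ forces another coordinate below
$2\delta$. Hence the limit is a symmetric measure $\nu_j$ independent of
$\mathbf f$. Let $\nu_1$ be the limit for $\mathbf f=(r)$. By \eqref{I} it is the
unit mass at $1$.

For squarefree $n$ we have $r(n)\log n=(\varpi*r)(n)$. Therefore, for $j\ge1$ and
continuous $G$,
\[
\int u_1G(u_1,\dots,u_j)\,d\nu_j=\int G(u_0+u_1,u_2,\dots,u_j)\,d\nu_{j+1}.
\]
In terms of the moments $m(b_1,\dots,b_j)=\int\prod_i(u_i^{b_i}/b_i!)\,d\nu_j$,
this says that
\[
m(b+1,b_2,\dots,b_j)=\frac1{b+1}\sum_{i=0}^bm(i,b-i,b_2,\dots,b_j).
\]
All the moments here have the same value of $N=\sum(b_i+1)$, and $\sum b_i$ is
smaller on the right. By symmetry and induction on $\sum b_i$, a moment depends
only on $N$. Taking $j=1$, we see that it equals $1/(N-1)!$. These are the
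moments of the measure $du_1\cdots du_{j-1}$ on the simplex, so $\nu_j$ is that
measure.

Now let $\kappa>0$ be small and fixed. Sorting $n$ by its number of prime factors,
we get
\begin{equation}\label{buch}
\frac LY\sum_{P^-(n)>x^\kappa}a_n=\frac LY\sum_pa_p+\Sigma_\kappa+o(1),\qquad
\Sigma_\kappa=\sum_{j\ge2}\frac1{j!}\int_{\min u_i>\kappa}
\frac{d\nu_j}{u_1\cdots u_j}.
\end{equation}
By \eqref{I} and the fundamental lemma, the left side is
\[
\big(1+O(\er^{-\eta/(2\kappa)})+o(1)\big)L\prod_{\ell\le x^\kappa}(1-1/\ell).
\]
The same is true when $a_n$ is the indicator function of $(x,cx]$ and $Y=(c-1)x$.
In that case the left side of \eqref{buch} tends to $1+\Sigma_\kappa$, by the
prime number theorem. Subtracting,
\[
\frac LY\sum_pa_p=1+O(\kappa^{-1}\er^{-\eta/(2\kappa)})+o(1).
\]
Let $\kappa\to0$. Every subsequence has a further subsequence to which this
argument applies, so the lemma follows.
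\end{proof}

\begin{proof}[Proof of Proposition \ref{AP}]
Let $E$ be any set of primes in $[x^\eta,x^{1-\eta}]$ with
$\mu(E)\ge\frac12L^{-A}$. Put $Y=(c-1)x\mu(E)$, and let $\omega_E(h)$ count the
primes of $E$ dividing $h$. It suffices to prove
\begin{equation}\label{goal}
\sum_{x<p\le cx}\omega_E(p-1)\sim Y/L,
\end{equation}
since we may take for $E$ the exceptional primes whose error has a given sign.

We first remove the effect of the weight \eqref{weight} by averaging over
disjoint systems of bands, a device from \cite{OAI}. Let $\EEE$ denote expectation
in the model where the events $\ell\mid h$, for $\ell\le W$, are independent with
probabilities $1/(\ell-1)$. For fixed $J$ and large $x$ we have $\WW\le2^J$. Also
$\EEE\WW\ge3^{-J}$, as one sees from the event that all $\omega_i=1$. Take
$R=7^J$ weights $\WW_1,\dots,\WW_R$ built from $RJ$ distinct exponents, and put
$\Omega=R^{-1}\sum_i\WW_i/\EEE\WW_i$. By independence,
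\begin{equation}\label{Omega}
0\le\Omega\le6^J,\qquad\EEE\Omega=1,\qquad\EEE(\Omega-1)^2\le(6/7)^J .
\end{equation}
We apply Lemma \ref{asieve} to $a_n=\omega_E(n-1)\Omega(n-1)$, $x<n\le cx$, with
$J=J(x)$ tending to infinity sufficiently slowly. Then $a_n\le L$.

Let $\Phi$ be $\Omega$ or $|\Omega-1|$. We claim that for $q\in E$ and rough
$d\le x^{\eta/2}$,
\begin{equation}\label{Kub}
\sum_{\substack{x<n\le cx\\q\mid n-1,\ d\mid n}}r(n)\Phi(n-1)
=\frac{(c-1)x}{qd}\big(\EEE\Phi+O(L^{-5})\big).
\end{equation}
Here $n$ runs through $\gg x^{\eta/2}$ terms of a progression with rough
difference. The summand is at most $L$, and it is a function of the indicators of
the events $\ell\mid n$ and $\ell\mid n-1$, for $\ell\le W$. Write it as a
multilinear polynomial in these indicators. The coefficients of degree $i$ are at
most $2^iL$ in absolute value. Truncate at degree $t=\lfloor\sqrt L\rfloor$. If
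exactly $v$ events occur, the error is zero for $v\le t$, and otherwise is at most
\[
L+L\sum_{i\le t}2^i\binom vi\le3^{t+1}L\binom v{t+1}.
\]
The sum of any monomial over the progression is within $O(1)$ of the value given
by independent uniform residues of $n$ modulo the primes $\ell\le W$. These errors
total $W^{O(t)}=x^{o(1)}$. For independent residues the truncation error has mean
at most $L(6K)^{t+1}/(t+1)!\ll L^{-5}$, and the summand has mean $\EEE\Phi$. This
proves \eqref{Kub}, and \eqref{I} follows on summing over $q\in E$.

Next fix $\delta$ and $j$. We show that the sum in \eqref{II} is $\ll xL^{-A-1}$
for every fixed $J\ge J_0(\delta,j,A)$. This gives \eqref{II} if $J(x)$ grows
slowly enough. Let $B$ be a large constant, and divide $I$ into $O(L^{B+1})$
intervals, each contained in some $[M,M(1+L^{-B})]$ with
$x^\delta\le M\le x^{1-\delta}$. On each of them, replace the factor $\log m$ in
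\[
\varpi(m)-r(m)=\Big(\one_{m\text{ prime}}-\frac{r(m)}{\log m}\Big)\log m
\]
by $\log M$, replace the condition $x<mn\le cx$ by $x<Mn\le cx$, and delete the
terms with $|\beta(n)|>L^B$. The second change affects only products $mn$ within
$O(xL^{-B})$ of $x$ or $cx$. The deleted terms satisfy
$|\beta|\le L^{-B}|\beta|^2$. By Cauchy's inequality and the bounds for moments of
$\tau$, the total cost is $\ll_JxL^{O_j(1)-B/2}$, which is acceptable for some
$B=B(j,A)$. Apply Theorem A to each interval and each $\WW_i$, with $N=x/M$,
$C=B$, $D=A+B+3$ and $F=\min(1,\eta\,\omega_E/2)$. This $F$ has the required
invariance, and it equals $\eta\,\omega_E/2$ on $[1,x^2]$. The bound follows.

Lemma \ref{asieve} now gives $\sum_pa_p\sim Y/L$. On the other hand, \eqref{Kub}
with $\Phi=|\Omega-1|$, an upper bound sieve and \eqref{Omega} give
\[
\sum_{x<p\le cx}\omega_E(p-1)\,|\Omega(p-1)-1|
\ll\frac YL\,\EEE|\Omega-1|+\frac Y{L^{3}}=o(Y/L).
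\]
This proves \eqref{goal}.
\end{proof}

We use the proposition in the following form.

\begin{lem}\label{leb}
Fix $0<\eta<1$ and $\eps,A>0$. For large $z$ there is a set $\BB$ of primes with
$\mu(\BB)\le(\log z)^{-A}$ such that, if $q>z$, $q\notin\BB$ and
$\eta\le s_1<s_2\le1/\eta$, then
\[
\Big|\sum_{\substack{p\succ q\\s_1<s(q,p)\le s_2}}\frac qp-(s_2-s_1)\Big|\le\eps .
\]
\end{lem}

\begin{proof}
Fix $c>1$ close to $1$. Apply Proposition \ref{AP} at each $x=c^i>z$, with $A+2$
for $A$, with $(c-1)^2$ for $\eps$, and with a sufficiently small value of its
parameter $\eta$. Let $\BB$ be the union of the exceptional sets. For
$q\notin\BB$, each interval $(c^i,c^{i+1}]$ meeting the range of summation
carries weight $(1+O(c-1))/i$. Now sum over $i$.
\end{proof}

\section{Upper bounds for long chains}\label{sec:upper}

From now on $y=\exp(\frac12K^{16})$, so that $y\le y(p)$ for $x/2<p\le x$.

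\begin{prop}\label{upper}
Fix $\theta,B\ge1$ and $\eps,A>0$. For large $x$ there is a set $\EX$ of primes
with $\mu(\EX)\le L^{-A}$ such that, for all $y<q\le x$ and $0\le k\le BK$,
\[
|\{x/2<p\le x:\ p\notin\EX,\ q\prec_kp\}|
\le\frac xq\,L^\eps\theta^{-k}
\Big(\frac{L^{\theta-1}}{(\log q)^\theta}+\one_{k\le\eps K}\Big).
\]
\end{prop}

Let $M_0$ be the least power of $2$ exceeding $\exp(K^2)$. A link is
\emph{short} if its multiplier is at most $M_0$, and \emph{long} otherwise. We
need two sieve lemmas. The first is a crude form of \cite[Lemma 5.1]{FKL}.

\begin{lem}\label{tuples}
There is an absolute constant $C_1$ with the following property. Let $Q\ge2$ and
$t\le L$, and take $t$ distinct integral forms $a_in+b_i$ with $1\le a_i\le x^2$
and $0\le b_i\le x^2$. Then the number of $n\in(Q,2Q]$ at which all of them are
prime is $\ll Q(C_1tK/\log Q)^t$, uniformly in $t$.
\end{lem}

\begin{proof}
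We may assume that $(a_i,b_i)=1$ for all $i$, as otherwise there is no such $n$.
Then no two forms are proportional, and
$P=t!\prod_ia_i\prod_{i<j}|a_ib_j-a_jb_i|$ is a positive integer with
$\log P\ll L^3$. So $\phi(P)/P\gg1/K$. Modulo each prime $\ell\le\sqrt Q$ with
$\ell\nmid P$, the number $n$ avoids $t$ classes. By the large sieve the count is
$\ll Q/G$, where $G$ is the sum of $\prod_{\ell\mid d}t/(\ell-t)$ over squarefree
$d\le\sqrt Q$ coprime to $P$. Since $t/(\ell-t)\ge(1-1/\ell)^{-t}-1$,
\[
G\ge\Big(\sum_{\substack{d\le Q^{1/(2t)}\\(d,P)=1}}\frac1d\Big)^t
\ge\Big(\frac{\phi(P)}P\cdot\frac{\log Q}{2t}\Big)^t.\qedhere
\]
\end{proof}

The second is a Brun--Titchmarsh inequality for almost all moduli, of the kind
introduced by Hooley (see \cite{Ho75}). We need it for very short progressions.

\begin{lem}\label{hooley}
There is an absolute constant $C_2$ such that, for $y/2\le Q\le x$ and
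$M\ge M_0$, all but $O(QL^7M^{-1/2})$ primes $q\in(Q,2Q]$ satisfy
\begin{equation}\label{regBT}
|\{M<m\le2M:qm+1\text{ \rm prime}\}|\le\frac{C_2M}{\log(qM)}.
\end{equation}
\end{lem}

\begin{proof}
For $M>Q$ this holds for every $q$, by the Brun--Titchmarsh inequality. Let
$M\le Q$. Take upper bound sieve weights $\xi_d$, $d\le\sqrt Q$, with $\xi_1=1$,
$|\xi_d|\le1$, $\sum_{d\mid n}\xi_d\ge0$ and $\sum\xi_d/d\ll1/\log Q$. The left
side of \eqref{regBT} is at most
\[
\sum_d\frac{\xi_d}{\phi(d)}\sum_{\chi\bmod d}\ \sum_{M<m\le2M}\chi(-qm).
\]
The principal characters give $M\sum\xi_d/d+O(L^2)\ll M/\log Q$. The others give
$\sum c_\chi\chi(q)$, summed over primitive $\chi$ of conductor $1<f\le\sqrt Q$,
where
\[
c_\chi=\chi(-1)\sum_{v\le\sqrt Q/f}\frac{\xi_{fv}}{\phi(fv)}S_v(\chi),\qquad
S_v(\chi)=\sum_{\substack{M<m\le2M\\(m,v)=1}}\chi(m).
\]
By Cauchy's inequality,
$|c_\chi|^2\ll L\phi(f)^{-2}\sum_v|S_v(\chi)|^2/\phi(v)$. For $f\le\sqrt M$ we use
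$|S_v(\chi)|\le\tau(v)f$, which follows by M\"obius inversion. For $f>\sqrt M$ we
use $\sum_{\chi\bmod f}|S_v(\chi)|^2\ll\phi(f)M(M/f+1)$. Together these give
$\sum|c_\chi|^2\ll L^5M^{3/2}$. By the dual form of the large sieve,
$\sum_{n\le2Q}|\sum c_\chi\chi(n)|^2\ll QL^5M^{3/2}$. Hence
$|\sum c_\chi\chi(q)|\le M/L$ with $O(QL^7M^{-1/2})$ exceptions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
We weight the links exponentially, as is usual for branching random walks
\cite{Big}. Choose $\Theta>0$ with $2C_2(\theta/\Theta+\er^{-\Theta})\le1$. Then
choose $\eps_1>0$ small in terms of $\eps,B,\Theta$, and put
\[
\psi(q)=(\log q)^\theta\min(\log q,L^{\eps_1})^\Theta,\qquad
w(q,p)=\theta\,\frac{q\psi(q)}{p\psi(p)} .
\]
The weight of a chain is the product of the weights $w$ of its links. A chain with
$k$ links from $q>y$ to $p\le x$ has weight
\begin{equation}\label{chainwt}
\theta^k\frac{q\psi(q)}{p\psi(p)}
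\ge\theta^k\,\frac qp\Big(\frac{\log q}L\Big)^\theta L^{-\eps_1\Theta}.
\end{equation}

\emph{Regular primes.} Below, $M$ runs over the powers of $2$ in $[M_0,x]$, and
$Q$ over those in $[y/2,x]$. A \emph{word} is a tuple $\sigma=(m_1,\dots,m_r)$
with $1\le r\le BK$ and $2\le m_i\le M_0$. It determines the forms $f_0(n)=n$,
$f_i(n)=m_if_{i-1}(n)+1$, and the product $P(\sigma)=m_1\cdots m_r$. There are
$\exp(O(K^3))$ words, and the sum of $1/P(\sigma)$ over words of length $r$ is at
most $(2K^2)^r$. Let $N(q;M,\sigma)$ count the $m\in(M,2M]$ for which
$f_0(qm+1),\dots,f_r(qm+1)$ are all prime. Put
\[
h=\lfloor K^4\rfloor,\quad r_0=\Big\lfloor\frac K{\sqrt{\log K}}\Big\rfloor,\quad
\rho(q)=\frac{4BC_1K^6}{\log q},\quad z=\exp(L^{\eps_1}/\er).
\]
Fix $\eta>0$ with $2C_2(\theta\eta+\er^{-\theta/\eta})\le\eps_1$. Call a prime
$q\in(y,x]$ \emph{regular} if it has the following four properties, and
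\emph{irregular} otherwise.
\begin{enumerate}
\item[(i)] The bound \eqref{regBT} holds for every $M$.
\item[(ii)] $N(q;M,\sigma)\le2h+2\er M\rho(q)^{r+1}$ for every $M$, every $r$ and
every word $\sigma$ of length $r$.
\item[(iii)] No chain of $r_0$ short links starts above $y$ and ends at $q$.
\item[(iv)] If $q>z$, the sum of $\theta(q/p)\er^{-\theta s(q,p)}$ over
$p\succ q$ with $\eta<s(q,p)\le1/\eta$ is at most $1+\eps_1$.
\end{enumerate}
We claim that the irregular primes have measure $O(L^{-A'})$ for every fixed $A'$.
For (i) this follows from Lemma \ref{hooley}. For (iv) it follows from Lemma
\ref{leb} and partial summation, because
$\int_0^\infty\theta\er^{-\theta s}ds=1$. For (iii), apply Lemma \ref{tuples} to
the first term of the chain. The primes failing (iii) then have measure
\[
\ll\sum_Q(2K^2)^{r_0}\Big(\frac{C_1(r_0+1)K}{\log Q}\Big)^{r_0+1}
\ll LK^{-r_0}\ll L^{-A'}.
\]
For (ii), fix $Q,M,\sigma$ and write $N(q)=N(q;M,\sigma)$. The forms
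$n\mapsto f_i(mn+1)$ are distinct for distinct pairs $(i,m)$, since their constant
terms $f_i(1)$ increase strictly with $i$. Apply Lemma \ref{tuples}, with
$t=h(r+1)\le2BK^5$, to each $h$-tuple of distinct values of $m$. This gives
\[
\sum_{Q<q\le2Q}N(q)(N(q)-1)\cdots(N(q)-h+1)\ll Q\big(M\rho(2Q)^{r+1}\big)^h .
\]
If $q$ violates the inequality in (ii), its summand is at least
$(N(q)/2)^h\ge(\er M\rho(2Q)^{r+1})^h$. So there are $O(Q\er^{-h})$ such $q$.
Summing over $Q,M,\sigma$ gives measure at most $\exp(O(K^3)-K^4)$, and the claim
follows.

\emph{Blocks.} A \emph{block} is a chain of primes $\le x$ made of one long link
followed by at most $BK$ short links. We show that for regular $q$,
\begin{equation}\label{blocks}
\begin{split}
&\text{the blocks starting at $q$ have total weight at most $1+3\eps_1$,}\\
&\text{and those ending in $(x/2,x]$ have total weight $O(1/L)$.}
\end{split}
\end{equation}
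By (i), any nonincreasing function $G\ge0$ satisfies
\begin{equation}\label{mono}
\sum_{\substack{q\prec p\text{ long}\\p\le x}}\frac qp\,G(s(q,p))
\le C_2\sum_M\frac{G(s(q,qM))}{\log(qM)}\le2C_2\int_0^\infty G(s)\,ds .
\end{equation}
Write $s=s(q,p)$. If $q\le z$, then
$\psi(q)/\psi(p)\le\exp(-\theta s-\Theta\min(s,1))$. By \eqref{mono} and the
choice of $\Theta$, the blocks with one link then have total weight at most $1$.
If $q>z$, we use $\psi(q)/\psi(p)\le\er^{-\theta s}$. By \eqref{mono}, the ranges
$s\le\eta$ and $s>1/\eta$ contribute at most $\eps_1$, provided we bound the
latter by the part of the middle sum with $s(q,2qM+1)>1/\eta$; that part is at
most $2C_2\er^{-\theta/\eta}$ for large $x$. Together with (iv), the blocks with
one link have total weight at most $1+2\eps_1$.

Now consider blocks whose first multiplier lies in $(M,2M]$ and whose other
multipliers form a word $\sigma$. Since $\theta\ge1$, property (ii) bounds their
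total weight by
\begin{equation}\label{blockwt}
\frac{\theta^{r+1}}{MP(\sigma)}\cdot\frac{\log q}{\log(qM)}\,N(q;M,\sigma)
\le\frac{2h\theta^{r+1}}{MP(\sigma)}
+\frac{2\er(\theta\rho(q))^{r+1}\log q}{P(\sigma)\log(qM)} .
\end{equation}
Summed over all $M$ and $\sigma$, the first term on the right is at most
$\exp(O(K\log K)-K^2)\ll1/L$. For the second, note that $\rho(q)\ll K^{-10}$, so
\begin{equation}\label{wordsum}
\sum_\sigma\frac{(\theta\rho(q))^{r+1}\log q}{P(\sigma)}
\ll K^2\rho(q)^2\log q\ll K^{-2}.
\end{equation}
As $\sum_M1/\log(qM)\ll K$, the blocks with more than one link have total weight
$O(1/K)$. This proves the first half of \eqref{blocks}.

A block with first multiplier $m$ and word $\sigma$ ends between $qmP(\sigma)$ and
$2qmP(\sigma)$, where $P(\sigma)=1$ if there is only one link. Also
$P(\sigma)=x^{o(1)}$. So if the block ends in $(x/2,x]$, then $\sigma$ confines
$M$ to $O(1)$ values, all with $\log(qM)\gg L$. The second half of \eqref{blocks}
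now follows from (i), \eqref{blockwt} and \eqref{wordsum}.

\emph{Chains.} By (iii), a chain of regular primes with at most $BK$ links
consists of fewer than $r_0$ short links followed by at most $BK$ blocks. By the
Brun--Titchmarsh inequality, the short links from any one prime have total weight
$O(\log_2M_0)=O(\log K)$. The possible initial runs therefore have total weight
$\exp(O(r_0\log\log K))=L^{o(1)}$. By \eqref{blocks}, the total weight of such
chains starting at a given $q$ is at most
\begin{equation}\label{total}
L^{3B\eps_1+o(1)}.
\end{equation}
Those which contain a block and end in $(x/2,x]$ have total weight at most
$L^{3B\eps_1-1+o(1)}$. Those which contain no block and end in $(x/2,x]$ have
total weight at most $L^{o(1)}$, and they occur only if $k<r_0\le\eps K$ and
$q>\sqrt x$. By \eqref{chainwt}, the stated bound holds for the number of $p$
reached from $q$ by a chain of regular primes with $k$ links.

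Let $\EX$ be the set of $p\le x$ with $q\prec_kp$ for some irregular $q$ and some
$0\le k\le BK$. It remains to bound $\mu(\EX)$. If $p\in\EX$ is regular, take the
last irregular term $q$ of such a chain, and let $q'$ be the next term. By
\eqref{chainwt} and \eqref{total}, the sum of $1/p$ for given $q'$ is at most
$L^{O(1)}/q'$, with exponent independent of $A'$. Summing over $q'$ by
\eqref{BTsum}, and then over $q$, gives $\mu(\EX)\le L^{O(1)-A'}$. Take $A'$
large.
\end{proof}

\begin{remark}\label{indep}
If we take $\psi(q)=(\log q)^{\theta+\Theta}$, the argument for $q\le z$ applies
to every $q$, and (iv) is not needed. Without Theorem A we thus obtain the
proposition with $L^{\Theta+1}$ in place of $L^\eps$. With $\theta=\er$ this gives
$H(p;y(p))\ll\log_2p$ for almost all $p$, and hence the upper bound in Corollary
\ref{corH}.
\end{remark}

\section{Lower bounds for long chains}\label{sec:lower}

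The idea of advancing by many links at a time while the density is small, and the
final sieve step, come from the proofs of Theorems 3(a) and 6 of \cite{FKL}. Lemma
\ref{leb} allows us to start from a very sparse set.

\begin{prop}\label{lower}
Fix $a\ge1$, $b\ge0$ and $\eps>0$. Let $z\ge3$ and $T=K-\log_2z\ge\eps K$. Let $S$
be a set of primes $\le z$ with $\mu(S)\ge L^{-b}$. Let $\varrho$ be the proportion
of primes in $(x/2,x]$ which lie at least $aT-\eps K$ links above some element of
$S$. Then, uniformly in $z$ and $S$ as $x\to\infty$:

{\rm(a)} if $a\ge\er$, we have $\varrho\ge L^{-b-\eps}\er^{Tg(a)}$;

{\rm(b)} if $Tg(a)\ge(b+\eps)K$, we have $\varrho\to1$.
\end{prop}

\begin{lem}\label{far}
There is an absolute constant $c_1>0$ such that the following hold for fixed
$\eps,A>0$, large $x$, and any set $S$ of primes with $\mu(S)\ge L^{-A}$.

{\rm(a)} If $\exp(L^\eps)\le X\le x$ and $S\subseteq[2,X^{1/3}]$, then at least
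$c_1\min(1,\mu(S))X/\log X$ primes in $(X/2,X]$ lie one link above $S$.

{\rm(b)} Suppose $\log_2q\le t$ on $S$, where $t\ge\eps K$, and let
$1\le\Delta\le K-t-2$. Then the primes $p$ one link above $S$ with
$t+2<\log_2p\le t+2+\Delta$ have measure at least $c_1\Delta\min(1,\mu(S))$.
\end{lem}

\begin{proof}
Let $c_0$ be a small absolute constant. If $S$ contains a prime below $2/c_0$,
then (a) follows from the prime number theorem for progressions. Otherwise,
passing to a subset if necessary, we may assume $\mu(S)\le c_0$. The count is at
least
\[
\sum_{q\in S}\big(\pi(X;q,1)-\pi(X/2;q,1)\big)
-\sum_{\substack{q,q'\in S\\q<q'}}\pi(X;qq',1)
\ge\Big(\frac{\mu(S)}3-O(\mu(S)^2)\Big)\frac X{\log X},
\]
by the Bombieri--Vinogradov and Brun--Titchmarsh theorems. This proves (a).
Summing over dyadic $X$ and decreasing $c_1$ gives (b).
\end{proof}

\begin{lem}\label{grow}
Fix $a\ge1$ and $\eps>0$. There are $0<\delta<1$, $G>0$ and positive integers
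$h,n$ with
\[
h\ge an\delta,\qquad\log G\ge n\delta(g(a)-\eps),
\]
such that the following holds for fixed $A$ and large $x$. Let
$I_i=\{p:i\delta<\log_2p\le(i+1)\delta\}$. Suppose that
$\eps K\le i\delta\le K-(n+1)\delta$, that $S\subseteq I_i$, and that
$L^{-A}\le\mu(S)\le L^{-\eps}$. Then the primes of $I_{i+n}$ lying $h$ links above
$S$ have measure at least $G\mu(S)$.
\end{lem}

\begin{proof}
Fix $\delta,h,n$ for now. Let $c_j(d)$ be the number of ways to write $d$ as an
ordered sum of $j$ integers $\ge2$. We show by induction on $j\le h$ that for
$0\le d\le n$ there is a set $S_{j,d}\subseteq I_{i+d}$ of primes $j$ links above
$S$ with
\begin{equation}\label{Sjd}
(\delta-\delta^2)^jc_j(d)\mu(S)\le\mu(S_{j,d})\ll\mu(S).
\end{equation}
The case $j=0$ is trivial. The upper bound can always be arranged by discarding
primes, since each has measure at most $\exp(-L^\eps)$. Assume \eqref{Sjd} for
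$j$, suppose $c_{j+1}(d)>0$, and let $S^*=\bigcup_{d'\le d-2}S_{j,d'}$. Then
\[
(\delta-\delta^2)^jc_{j+1}(d)\mu(S)\le\mu(S^*)\ll\mu(S).
\]
For $q\in S^*$, the condition $p\in I_{i+d}$ places $s(q,p)$ in an interval of
length $\delta$ inside $[\delta,(n+1)\delta]$. Apply Lemma \ref{leb} with
$z=\exp(L^\eps)$, error $\delta^2/2$ and $\mu(\BB)\le L^{-A-1}$. By
inclusion-exclusion and \eqref{BTsum}, the primes of $I_{i+d}$ one link above
$S^*$ have measure at least
\[
(\delta-\delta^2/2)\big(\mu(S^*)-\mu(\BB)\big)-O(K\mu(S^*)^2)
\ge(\delta-\delta^2)\mu(S^*).
\]
This completes the induction, and we may take $G=(\delta-\delta^2)^hc_h(n)$.

Let $\delta<1/(2a)$ and $n=\lfloor h/(a\delta)\rfloor$. Then
$c_h(n)=\binom{n-h-1}{h-1}\ge(n-2h)^{h-1}/(h-1)!$. By Stirling's formula,
\[
\liminf_{h\to\infty}\frac{\log G}{n\delta}
\ge a\log\frac{(1-\delta)(1-2a\delta)\er}a .
\]
The right side tends to $g(a)$ as $\delta\to0$. Take $\delta$ small and then $h$
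large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\eps_1$ be small in terms of $a$ and $\eps$. Put $\Delta_0=\max(1,\er/c_1)$
and $\eps_2=(\Delta_0+4)\eps_1$. Take $\delta,G,h,n$ from Lemma \ref{grow}, with
$\eps_1$ in place of $\eps$. By Lemma \ref{far}(b) with $t=\log_2z+\eps_1K$ and
$\Delta=1$, some $I_i$ with $t\le i\delta\le t+3$ contains a set of primes one
link above $S$ of measure at least $L^{-b-\eps_1}$.

Apply Lemma \ref{grow} repeatedly, for as long as the primes produced satisfy
$\log_2p\le(1-\eps_2)K$. Whenever the measure exceeds $L^{-\eps_1}$, first discard
primes to bring it into $[\frac12L^{-\eps_1},L^{-\eps_1}]$. After $N$ applications
the measure is at least
\[
\tfrac12\min\big(L^{-\eps_1},L^{-b-\eps_1}G^N\big),
\]
so it stays above a fixed power of $1/L$. At the end
$Nn\delta=T-(\eps_1+\eps_2)K+O(1)$. We obtain a set $S'$ lying
$Nh+1\ge aT-\eps K$ links above $S$, with
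\[
\mu(S')\ge\tfrac12\min\big(L^{-\eps_1},L^{-b-O_a(\eps_1)}\er^{Tg(a)}\big).
\]
If $a\ge\er$ then $g(a)\le0$, and Lemma \ref{far}(a) with $X=x$ gives (a).

In case (b) we have $\mu(S')\ge\frac12L^{-\eps_1}$. Each use of Lemma
\ref{far}(b) with $\Delta=\Delta_0$ multiplies the measure by at least $\er$,
until it exceeds $1$. This takes at most $\eps_1K+2$ steps. One more step, with
$\Delta=\sqrt K$, gives a set $S''$ above $S'$ with $\mu(S'')\gg\sqrt K$. These
steps raise the upper bound for $\log_2p$ by at most $(\Delta_0+3)\eps_1K$, so
$S''\subseteq[3,x^{1/4}]$. By Brun's sieve, the number of $p\le x$ for which
$p-1$ has no prime factor in $S''$ is $\ll(x/L)\er^{-\mu(S'')}=o(x/L)$.
\end{proof}

\section{Proof of Theorems \ref{LLN}, \ref{LD} and \ref{iterates}}
\label{sec:proofs}

It is enough to consider $p$ or $n$ in $(x/2,x]$. Sum the bound of Proposition
\ref{upper} over $q>z$. For fixed $\theta,B,\eps_1,A$, and for $y\le z\le x$ and
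$\eps_1K<k\le BK$, we get
\begin{equation}\label{tail}
|\{x/2<p\le x:H(p;z)>k\}|\ll\frac xL
\Big(KL^{\eps_1}\theta^{-k}\Big(\frac L{\log z}\Big)^\theta+L^{-A}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{LLN}]
Let $0<\eps<1$, $y\le z\le x$ and $T=K-\log_2z$. Take $\theta=\er$,
$\eps_1=\eps/2$ and $k=\lfloor\er T+\eps K\rfloor$ in \eqref{tail}. Then
$H(p;z)\le\er T+\eps K$ with $o(x/L)$ exceptions.

The inequality $H(p;z)\ge\er T-\eps K$ is trivial if $T\le\eps K/3$. Otherwise let
$S$ be the set of primes in $(z,z^3]$, so that $\mu(S)\ge1$. Apply Proposition
\ref{lower}(b) with $z^3$ in place of $z$, with $b=0$ and $a=\er-\eps/2$, and with
a sufficiently small value of its parameter $\eps$. Since $g(a)>0$, this gives the
inequality with $o(x/L)$ exceptions.

Use both bounds at $O(1/\eps)$ values of $z$, including $y$ and $x$, for which
$\log_2z$ has gaps at most $\eps K$. As $H(p;z)$ is monotone in $z$, the theorem
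follows with $O(\eps)$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LD}]
For the upper bound use \eqref{tail} with $z=y$, $\theta=a$ and
$k=\lfloor aK\rfloor-2$, taking $\eps_1$ small and $A$ large. For the lower bound
let $S$ be the set of primes in $(y^2,y^6]$. Apply Proposition \ref{lower}(a) with
$z=y^6$, $b=0$, and $a+2\eps$ in place of $a$. Here $T\sim K$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iterates}]
On $(x/2,x]$ the integer $k$ takes at most two values, both $aK+O(1)$. Fix one of
them. Let $\eps$ be small and put $z_\pm=\exp(L^{1-a/\er\pm\eps})$. Since
$\lambda_k(n)\mid\phi_k(n)$, it suffices to prove that
$P^+(\lambda_k(n))>z_-$ and $P^+(\phi_k(n))\le z_+$ for almost all $n$.

For fixed $\delta>0$, all but $O(\delta x)$ integers $n\le x$ have a prime factor
$p>x^\delta$. By Theorem \ref{LLN}, the primes in $(x^\delta,x]$ with
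$H(p;z_-)\le k$ have measure $o(1)$, so only $o(x)$ integers $n\le x$ are
divisible by one of them. If $p\mid n$ and $q\prec_kp$, then
$q\mid\lambda_k(n)$. This proves the lower bound.

For the upper bound, call $n$ \emph{plain} if no $\phi_j(n)$ with $0\le j\le k$ is
divisible by the square of a prime $>z_+$. If $n$ is plain and $q>z_+$ divides
$\phi_k(n)$, then $q\prec_kp$ for some $p\mid n$. Apply \eqref{tail} with
$\theta=\er$ and small $\eps_1$ at each scale $X=x/2^i>z_+$, noting that
$\log_2X\asymp K$. The proportion of primes in $(X/2,X]$ with $H(p;z_+)>k$ is
$O(L^{-\eps})$. So these primes have total measure $O(KL^{-\eps})$, and only
$o(x)$ plain $n$ have $P^+(\phi_k(n))>z_+$.

It remains to count the $n$ which are not plain (compare the proof of
\cite[Theorem 5]{FKL}). Take $j$ minimal with $q^2\mid\phi_j(n)$ for some $q>z_+$.
If $j\ge1$, then either $q^2\mid p-1$ for a prime $p\mid\phi_{j-1}(n)$, or $q$
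divides both $p-1$ and $p'-1$ for two such primes. By minimality, each of $p,p'$
lies $j-1$ links below a prime factor of $n$. In the second case, follow the two
chains upward. Either they end at distinct prime factors of $n$, or they first
meet at a prime which is $1$ modulo the product of its two predecessors, and from
there we follow only one of them. In every case, sum over $n$ and then over the
primes from the top down, using \eqref{BTsum}. The number of $n$ is at most
\[
x\sum_{j\le k}(j+2)(CK)^{2j}\sum_{q>z_+}q^{-2}
\le\frac{x\exp(O(K\log K))}{z_+}=o(x),
\]
where $C$ is an absolute constant.
\end{proof}

\section{The small primes: proof of Theorem \ref{criterion}}\label{sec:small}

By Corollary \ref{corH}, $c^*\ge\er$. For the upper bound, suppose that
$\gamma>0$. Fix $\theta$ with $0<\log\theta<\min(\gamma,1)$, fix
$c>\theta/\log\theta$, and let $\eps$ be small. Put $n=\lceil cK\rceil$. We count
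the primes $p\in(x/2,x]$ which end a chain $p_1\prec\dots\prec p_n=p$. By
\eqref{tail}, those with $p_1>y$ form a proportion at most
$L^{\theta-c\log\theta+O(\eps)}+o(1)$.

Otherwise let $p_j$ be the last term $\le y$, so that $j<n$ and $H(p_j)\ge j$. We
have
\begin{equation}\label{bottom}
\sum_{\substack{q\le y\\H(q)\ge j}}\frac1q\le L^{2\eps}\theta^{-j}.
\end{equation}
Indeed, if $j\ge\eps K$, then $y\le\exp(j^{17})$ and the sum is at most
$U(j)\le\theta^{-j}$. If $j<\eps K$, the sum is $O(\log K)$ and
$\theta^j\le L^\eps$. Given $p_{j+1}$, Proposition \ref{upper} leaves at most
\[
\frac{2x}{p_{j+1}}L^{\theta-1+\eps}\theta^{-(n-j-1)}
\]
choices for $p\notin\EX$. Sum over $p_{j+1}$ by \eqref{BTsum}, over $p_j$ by
\eqref{bottom}, and then over $j$. The proportion of such $p$ is again at most
$L^{\theta-c\log\theta+O(\eps)}+o(1)$, which tends to $0$. Hence
$c^*\le\theta/\log\theta$. Letting $\log\theta\to\min(\gamma,1)$ gives the
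required upper bound.

Now suppose that $\gamma<\gamma'<1$. Put $a=\er^{\gamma'}$, so that
$g(a)=a(1-\gamma')>0$. Let $\eps$ be small and put $b=g(a)-2\eps$. There are
arbitrarily large $k$ with $U(k)\ge\er^{-\gamma'k}$. For such a $k$, define $x$ by
$bK=\gamma'k$, and let
\[
z=\exp(k^{17}),\qquad S=\{q\le z:H(q)\ge k\}.
\]
Then $\mu(S)\ge L^{-b}$ and $T=K-\log_2z\sim K$. By Proposition \ref{lower}(b),
all but $o(x/L)$ primes in $(x/2,x]$ satisfy
\[
H(p)\ge k+aT-\eps K
\ge\Big(\frac{a(1-\gamma')}{\gamma'}+a-O(\eps)\Big)K
=\Big(\frac{\er^{\gamma'}}{\gamma'}-O(\eps)\Big)K .
\]
Thus $c^*\ge\er^{\gamma'}/\gamma'$, and we let $\gamma'\to\gamma$. Since
$\er^\gamma/\gamma>\er$ for $\gamma<1$, Theorem \ref{criterion} follows.

\begin{proof}[Proof of Corollary \ref{Cunn}]
Suppose that $H(q)\ge(1+\eps)\log q$ for infinitely many $q$. Taking $k=H(q)$ gives
$U(k)\ge1/q\ge\er^{-k/(1+\eps)}$. So $\gamma<1$, and the Conjecture fails. For the
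second assertion, a Cunningham chain of $k$ primes starting at $p$ ends at a prime
$q<2^kp$ with $H(q)\ge k$. Hence $k\le(1+o(1))(k\log2+\log p)$.
\end{proof}

\end{document}
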